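\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\T}{\mathbb T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The Stability Threshold for Power-Law Expanding Spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which non-accelerating FLRW solutions \(a\propto T^p\) of Einstein's equations, coupled to a scalar field with a positive exponential potential, are future stable on a torus \(\T^n\).
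For \(p>2/(n+1)\) we prove stability with no symmetry assumption.
In three space dimensions this lowers Bernhardt's bound \(p>2/3\) to \(p>1/2\).
For \(p\le 2/(n+1)\), endpoint included, we prove instability in a sense that does not depend on coordinates.
Below the threshold we exhibit perturbations which flow to a different attractor, of the kind known from \(T^2\)-symmetric vacuum spacetimes.
\end{abstract}

\maketitle

\section{Introduction}

Accelerated expansion is known to stabilize many cosmological solutions of Einstein's equations.
Much less is known when the expansion decelerates.
On a compact spatial manifold, waves then circle the universe forever without dispersing, and one must ask whether their energy is diluted faster than that of the background.
It is natural to look for the slowest expansion rate which is still stable.

The simplest model with an adjustable rate is a scalar field with an exponential potential.
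In dimension \(n+1\), \(n\ge2\), the equations are
\begin{equation}\label{einstein}
\Ric[\bar g]=d\phi\otimes d\phi+\tfrac{2}{n-1}\mathcal V(\phi)\,\bar g,\qquad
\Box_{\bar g}\phi=\mathcal V'(\phi),\qquad
\mathcal V(\phi)=\mathcal V_0e^{-\lambda\phi},
\end{equation}
with \(\mathcal V_0,\lambda>0\).
Put \(p:=4/((n-1)\lambda^2)\).
If \(p>1/n\), then on every flat torus \(\T^n\) there is the FLRW solution
\begin{equation}\label{flrw}
\bar g_b=-dT^2+a^2\delta_{ij}dx^idx^j,\qquad a=(T/T_0)^p,\qquad
\phi_b=\phi_0+\tfrac2\lambda\log(T/T_0).
\end{equation}
Here \(T_0=(n-1)p\), and \(\phi_0\) is fixed by \(\mathcal V(\phi_0)=p(np-1)(n-1)/(2T_0^2)\).
We pose data at \(T=T_0\).
Since the torus is arbitrary, scaling shows that this is no restriction.

Heinzle and Rendall \cite{HR} proved future stability of \eqref{flrw} for a discrete set of exponents \(p>1\), and Ringstr\"om \cite{Rpower} proved it for all \(p>1\) and \(n\ge3\).
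Recently Bernhardt \cite{Be} proved stability for \(n=3\) and \(2/3<p<1\).
This was the first stability theorem for a decelerating solution without symmetry, and to our knowledge it is the best result on \eqref{flrw} with \(p<1\).
It leaves open the range \(1/3<p\le2/3\), as well as \(p=1\).

We settle these cases.
Let us first say what we mean by stability.
Let \(t\) be conformal time, so that \(dt=dT/a\) and \(t=0\) at \(T=T_0\).
Then \(\bar g_b=a^2\eta\) with \(\eta\) the Minkowski metric, and \(t\) ranges over \([0,\infty)\) when \(p\le1\).

\begin{defn}\label{def stable}
A maximal globally hyperbolic development is \emph{\(\delta\)-close} to \eqref{flrw} if the causal future of the initial hypersurface can be identified with \([0,\infty)\times\T^n\), by some diffeomorphism, so that
\[
|a^{-2}\bar g_{\alpha\beta}-\eta_{\alpha\beta}|+|\phi-\phi_b|\le\delta\quad\text{everywhere.}
\]
The solution \eqref{flrw} is \emph{future stable} if, for each \(\delta>0\), all data in some \(C^\infty\) neighborhood of its own data have \(\delta\)-close developments.
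\end{defn}

Our two main results, Theorems \ref{stable thm} and \ref{unstable thm}, imply that for \(1/n<p\le1\)
\[
\text{\emph{the solution \eqref{flrw} is future stable if and only if} }\ p>\frac{2}{n+1}.
\]
On the stable side we obtain much more than Definition \ref{def stable} requires.
The perturbed spacetimes are future causally geodesically complete, and they converge at explicit rates to the FLRW solution on a nearby flat torus.
On the unstable side the weakness of the definition is an advantage, since it shows that no choice of gauge removes the instability.
Table \ref{table} summarizes the situation for \(n=3\).

\begin{table}[h]
\begin{tabular}{lll}
\(p>1\) & stable & \cite{Rpower}\\
\(2/3<p<1\) & stable & \cite{Be}\\
\(1/2<p\le2/3\), and \(p=1\) & stable & Theorem \ref{stable thm}\\
\(1/3<p\le1/2\) & unstable & Theorem \ref{unstable thm}
\end{tabular}
\medskip
\caption{Future stability of \eqref{flrw} on \(\T^3\).}\label{table}
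\end{table}

The value of the threshold has a simple heuristic explanation.
Short waves behave like radiation \cite{Is}, whose density is proportional to \(a^{-(n+1)}\), while the background density is proportional to \(T^{-2}\).
For homogeneous models containing a radiation fluid, the corresponding transition was found by Copeland, Liddle and Wands \cite{CLW}.

Our method is the one that Berger, Isenberg and Layne \cite{BIL}, following LeFloch and Smulevici \cite{LS}, applied to \(T^2\)-symmetric vacuum spacetimes.
One adds a correction to the energy of the waves so that it decays at the right rate, derives an ordinary differential equation for a few spatial means, and couples the two by a bootstrap.
Such corrections go back to \cite{CBM,Rwave}.
Bernhardt also separates means from oscillations.
We take from \cite{Be} the use of the inverse conformal metric as unknown, and the idea of controlling the means of the lapse and shift through the gauge condition.

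The new ingredient on the stable side is the gauge.
In \cite{Be} the conformal factor is a fixed function of time, and the damping coefficients differ from one component to another.
We use the scalar field itself as conformal factor, as is done near the big bang in \cite{BO}, and we choose the gauge source so that all first order linear couplings cancel.
Every unknown is then damped exactly like a linear wave on \eqref{flrw}, and a single corrected energy serves for the whole system.
On the unstable side, we find a class of plane waves which obeys the polarised equations of \cite{BIL,LS} with one constant changed.
The attractor of those papers branches off from the FLRW solution exactly at \(p=2/(n+1)\).

Other matter models are treated in related work.
Taylor \cite{Ta} proved stability of a decelerating solution with massless Vlasov matter on \(\mathbb R^3\) in spherical symmetry, and Bernhardt, Fajman and Wyatt \cite{BFW} proved stability of Einstein--de Sitter universes with a polytropic fluid.
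We stress that for \(p\le2/(n+1)\) we find the late time behavior only of our plane waves.
Open sets of data without symmetry are shown to leave the neighborhood of \eqref{flrw}, but we do not determine where they go.

\section{Preliminary Computations}

Throughout, \(1/n<p\le1\).
Define
\[
\mu:=\frac{\lambda^2}{4}-\frac1{n-1}=\frac{1-p}{(n-1)p}\in[0,1),
\]
so that \(p>2/(n+1)\) is equivalent to \(\mu<1/2\), and \(2\mathcal V(\phi_0)=1-\mu\).
Our unknowns are
\[
f:=\tfrac2\lambda(\phi-\phi_0),\qquad g:=e^{-2f/(n-1)}\bar g .
\]
From now on \(\nabla\), \(\Box\), \(\Ric\) and raised indices refer to \(g\).
Let \(\Box_f:=\Box+\nabla^\alpha f\,\partial_\alpha\), and
\[
S:=\Ric-\nabla^2f-\mu\,df\otimes df,\qquad Z:=\Box_ff+(1-\mu)e^{-2\mu f}.
\]
The conformal transformation laws give
\begin{equation}\label{conformal}
\Ric[\bar g]-d\phi\otimes d\phi-\tfrac{2}{n-1}\mathcal V\bar g=S-\tfrac{1}{n-1}Zg,\qquad
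\Box_{\bar g}\phi-\mathcal V'=\tfrac\lambda2e^{-2f/(n-1)}Z .
\end{equation}
Thus \eqref{einstein} is equivalent to \(S=0\), \(Z=0\).
For arbitrary \(g\) and \(f\), the contracted Bianchi identity and \(\dv\nabla^2f=d\Box f+\Ric(\nabla f,\cdot)\) yield
\begin{equation}\label{bianchi}
\dv S-\tfrac12d\tr S+S(\nabla f,\cdot)=-\tfrac12dZ-\mu Z\,df .
\end{equation}
The solution \eqref{flrw} becomes \(g=\eta\), \(f=s(t)\), where
\[
\cH(t):=\frac1{1+\mu t},\qquad s(t):=\int_0^t\cH,\qquad\text{so that}\qquad
\cH=e^{-\mu s}\le1,\quad \partial_t\cH=-\mu\cH^2,\quad e^s=a^{n-1}.
\]

We work in coordinates \(x^0=t,x^1,\dots,x^n\) on \([0,\infty)\times\T^n\).
Greek indices start at \(0\), Latin indices at \(1\), and parentheses denote symmetrization.
Put
\[
\psi:=f-s,\qquad U:=(g^{\alpha\beta}-\eta^{\alpha\beta},\psi),\qquad
X^\alpha=X^\alpha(U):=g^{0\alpha}+e^{-2\mu\psi}\delta^\alpha_0 .
\]
Our gauge condition is
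\begin{equation}\label{gauge}
\Box_fx^\alpha=W^\alpha,\qquad W^\alpha:=-\cH e^{-2\mu\psi}\delta_0^\alpha .
\end{equation}
Written out, it reads
\begin{equation}\label{gauge2}
\partial_\beta g^{\alpha\beta}+g^{\alpha\beta}\left(\partial_\beta\psi-\tfrac12g_{\gamma\delta}\partial_\beta g^{\gamma\delta}\right)+\cH X^\alpha=0 .
\end{equation}

\begin{rem}
If \(m=1/\mu\) is an integer, then \(S=Z=0\) says that \(g+m^2e^{2\mu f}g_{\mathbb H^m}\) is Ricci flat, and \eqref{gauge} is the wave map gauge relative to the background.
This motivates the choice but is not used below.
A different dimensional reduction underlies \cite{HR}.
\end{rem}

Let \(P:=g^{\alpha\beta}\partial_\alpha\partial_\beta+W^\alpha\partial_\alpha\) and \(Q^{\alpha\beta}:=g^{\gamma\delta}g^{\epsilon\zeta}\Gamma^\alpha_{\gamma\epsilon}\Gamma^\beta_{\delta\zeta}\).
The reduced equations are
\begin{align}
\tfrac12Pg^{\alpha\beta}&=\mu\cH^2g^{0(\alpha}X^{\beta)}+2\mu\cH X^{(\alpha}\nabla^{\beta)}\psi+\mu\nabla^\alpha\psi\nabla^\beta\psi+Q^{\alpha\beta},\label{red g}\\
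P\psi&=\mu\cH^2X^0 .\label{red psi}
\end{align}
Given data for \eqref{einstein}, we set \(g^{00}=-1\) and \(g^{0i}=0\) at \(t=0\).
The data then determine \(g^{ij},\psi\) and their time derivatives, and \eqref{gauge2} determines \(\partial_tg^{0\alpha}\).

\begin{lem}\label{reduction}
If the data satisfy the constraint equations, then the solution of \eqref{red g}, \eqref{red psi} with these initial values satisfies \eqref{gauge} and \(S=Z=0\).
\end{lem}

\begin{proof}
Let \(\Upsilon^\alpha:=\Box_fx^\alpha-W^\alpha\), so that \(\Box_f=P+\Upsilon^\alpha\partial_\alpha\) on functions.
Bochner's formula for \(\Box_f\), applied to \(g^{\alpha\beta}=g(\nabla x^\alpha,\nabla x^\beta)\), is
\begin{equation}\label{bochner}
\tfrac12\Box_fg^{\alpha\beta}=Q^{\alpha\beta}+g^{\gamma(\alpha}\partial_\gamma(W+\Upsilon)^{\beta)}+\mu\nabla^\alpha f\nabla^\beta f+S^{\alpha\beta}.
\end{equation}
We have \(\partial_\gamma W^\beta=\mu e^{-2\mu\psi}(\cH^2\delta^0_\gamma+2\cH\partial_\gamma\psi)\delta_0^\beta\) and \(\nabla^\alpha f=\cH g^{0\alpha}+\nabla^\alpha\psi\).
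Hence the right side of \eqref{red g} equals
\[
Q^{\alpha\beta}+g^{\gamma(\alpha}\partial_\gamma W^{\beta)}+\mu\nabla^\alpha f\nabla^\beta f .
\]
Subtracting \eqref{red g} from \eqref{bochner} gives
\[
S^{\alpha\beta}=\tfrac12\Upsilon^\gamma\partial_\gamma g^{\alpha\beta}-g^{\gamma(\alpha}\partial_\gamma\Upsilon^{\beta)}=-\nabla^{(\alpha}\Upsilon^{\beta)} .
\]
Since \(Ps=-\cH^2(\mu g^{00}+e^{-2\mu\psi})\), equation \eqref{red psi} says that \(Pf=-(1-\mu)e^{-2\mu f}\).
That is, \(Z=\Upsilon^\alpha\partial_\alpha f\).
With these expressions for \(S\) and \(Z\), the identity \eqref{bianchi} is a linear homogeneous wave equation for \(\Upsilon\).

At \(t=0\) we have \(\Upsilon=0\), and so \(Z=0\).
By \eqref{conformal}, the constraints then state that \(S-\frac12(\tr S)g\) vanishes when contracted with the unit normal \(\partial_t\).
This contraction is \(-\frac12\nabla_{\partial_t}\Upsilon\).
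Therefore \(\Upsilon\equiv0\).
\end{proof}

Divide the reduced equations by \(g^{00}\), and use \(-e^{-2\mu\psi}/g^{00}=1-X^0/g^{00}\).
They take the form
\begin{equation}\label{system}
\mathcal LU:=U_{tt}+\cH U_t-2\mathsf b^iU_{it}-\mathsf a^{ij}U_{ij}
=\mu\cH^2B(U)+\cH A^\gamma(U)\partial_\gamma U+\mathcal Q(U)(\partial U,\partial U).
\end{equation}
Here \(\mathsf a^{ij}=-g^{ij}/g^{00}\) and \(\mathsf b^i=-X^i/g^{00}\).
The functions \(A^\gamma,B\) and the quadratic form \(\mathcal Q\) are smooth near \(U=0\) and do not depend on \(t\).
We need two further facts.
First, \emph{each \(A^\gamma\) is a linear combination of the \(X^\alpha\) with smooth coefficients.}
Second, the components of \(B\) belonging to \(\psi\) and \(g^{ij}\) are
\begin{equation}\label{B}
B^\psi=X^0/g^{00},\qquad B^{ij}=2X^iX^j/g^{00}.
\end{equation}

\begin{defn}
Fix an integer \(r>n/2+1\).
Let \(\av{\cdot}\) be the mean over \(\T^n\), let \(D\) denote spatial derivatives and \(\partial\) spacetime derivatives, and let a prime denote \(d/ds=\cH^{-1}d/dt\).
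Put
\[
\bar U:=\av U,\qquad \bar X:=X(\bar U),\qquad
\cN:=\|\partial DU\|_{H^{r-1}},\qquad
\Theta:=|\bar X|+|\bar U'|+\cN/\cH .
\]
\end{defn}

We write \(F\lesssim G\) or \(F=O(G)\) if \(|F|\le CG\), where \(C\) depends only on \(n,p,r\) and the torus.
Until the end of Section \ref{ode section} we assume that
\begin{equation}\label{standing}
|\bar U|\le\delta,\qquad\Theta\le\delta,
\end{equation}
where \(\delta\) is small in terms of the same quantities.
The Poincar\'e inequality and the Moser estimates then give
\begin{equation}\label{basic}
\|U-\bar U\|_{H^{r+1}}+\|\partial_t(U-\bar U)\|_{H^r}\lesssim\cN,\qquad
\|\partial U\|_{H^r}\lesssim\cH\Theta,\qquad
\|X(U)\|_{H^{r+1}}\lesssim\Theta .
\end{equation}

Below, \(\sum\) denotes the sum over all \(w=D^IU\) with \(1\le|I|\le r\).
Each such \(w\) has mean zero.
The energy is
\[
E:=\frac12\sum\av{|w_t|^2+\mathsf a^{ij}w_i\cdot w_j},
\]
which is comparable to \(\cN^2\).
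Our errors will be bounded by
\[
\mathcal R:=(\Theta+\mu\cH)\cH E .
\]

\begin{lem}\label{commute}
Each \(w\) satisfies \(\|\mathcal Lw\|_{L^2}\lesssim(\Theta+\mu\cH)\cH\cN\), and
\begin{equation}\label{E evol}
\partial_tE=-\cH\sum\av{|w_t|^2}+O(\mathcal R).
\end{equation}
\end{lem}

\begin{proof}
As \(r-1>n/2\), we have \(\|D^Ju\,D^Kv\|_{L^2}\lesssim\|u\|_{H^{r-1}}\|v\|_{H^{r-1}}\) whenever \(|J|+|K|\le r-1\).
Apply \(D^I\) to \eqref{system}.
Each commutator term is a product of this type, with \(u=D\mathsf a\) or \(D\mathsf b\) and \(v=\partial DU\).
It is therefore \(O(\cN^2)=O(\Theta\cH\cN)\) in \(L^2\).
For the right side of \eqref{system}, the bounds \eqref{basic} and the structure of \(A^\gamma\) give
\[
\|DB(U)\|_{H^{r-1}}\lesssim\cN,\qquad
\|D(A^\gamma\partial_\gamma U)\|_{H^{r-1}}\lesssim\Theta\cN,\qquad
\|D(\mathcal Q(\partial U,\partial U))\|_{H^{r-1}}\lesssim\cH\Theta\cN .
\]
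This proves the first claim.
For the second, multiply \(\mathcal Lw\) by \(w_t\), integrate by parts, and use \(|\partial\mathsf a|+|\partial\mathsf b|\lesssim\cH\Theta\).
\end{proof}

Equation \eqref{E evol} damps only the kinetic half of \(E\).
The correction of the next section spreads the damping evenly over both halves.

\section{The Correction and Its Bounds}

Define
\[
\Lambda:=\sum\Big\langle\frac12\cH\,w\cdot w_t+\frac{1+\mu}4\cH^2|w|^2\Big\rangle .
\]
The first term is the analogue of the correction in \cite{BIL}.
The second cancels a cross term and keeps \(E+\Lambda\) positive even when \(\cH\) is not small.

\begin{lem}\label{cor bound}
We have \(|\Lambda|\lesssim\cH E\) and \(E+\Lambda\ge E/2\).
\end{lem}

\begin{proof}
The first bound follows from the Poincar\'e inequality, because \(\av w=0\).
The second follows from
\(\frac12|w_t|^2+\frac12\cH w\cdot w_t+\frac14\cH^2|w|^2=\frac14|w_t|^2+\frac14|w_t+\cH w|^2\).
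\end{proof}

\begin{lem}\label{cor evol}
The correction satisfies
\[
\partial_t\Lambda=\frac12\cH\sum\av{|w_t|^2-\mathsf a^{ij}w_i\cdot w_j}+O(\mathcal R).
\]
\end{lem}

\begin{proof}
Integration by parts gives
\[
\partial_t\av{w\cdot w_t}=\av{|w_t|^2-\mathsf a^{ij}w_i\cdot w_j-\cH w\cdot w_t}
+\av{w\cdot\mathcal Lw-2\partial_i(\mathsf b^iw)\cdot w_t-\partial_i\mathsf a^{ij}\,w\cdot w_j}.
\]
The last mean is \(O(\mathcal R/\cH)\), by Lemma \ref{commute} and \(|\mathsf b|+|D\mathsf b|+|D\mathsf a|\lesssim\Theta\).
Since \(\partial_t\cH=-\mu\cH^2\), the first term of \(\Lambda\) contributes \(-\frac{1+\mu}2\cH^2\av{w\cdot w_t}\) in addition to the asserted expression.
The derivative of the second term is
\[
\tfrac{1+\mu}2\cH^2\av{w\cdot w_t}-\tfrac{\mu(1+\mu)}2\cH^3\av{|w|^2}.
\]
The cross terms cancel, and what remains is \(O(\mu\cH^3E)=O(\mathcal R)\).
\end{proof}

\section{The Corrected Energy}

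Let \(\cE:=E+\Lambda\).
By Lemma \ref{cor bound}, \(\cE\) is comparable to \(E\), and so to \(\cN^2\).
If \(\mu>0\), set \(\gamma:=1/2\).
If \(\mu=0\), fix \(\gamma\in(0,1/4]\), depending only on \(n,r\) and the torus, so small that \(E\ge2\gamma\cE\).

\begin{prop}\label{energy prop}
Under \eqref{standing},
\[
\cE'\le\left(-2\gamma+C\Theta+C\mu\cH\right)\cE .
\]
\end{prop}

\begin{proof}
Adding \eqref{E evol} and Lemma \ref{cor evol} gives \(\partial_t\cE=-\cH E+O(\mathcal R)\).
Thus
\[
\cE'=-E+O\big((\Theta+\mu\cH)\cE\big).
\]
If \(\mu=0\), we are done.
If \(\mu>0\), then \(E=\cE+O(\cH\cE)\) by Lemma \ref{cor bound}, and we absorb a factor \(1/\mu\) into \(C\).
\end{proof}

For \(\mu>0\) we therefore expect \(\cN\) to decay like \(e^{-s/2}\).
The errors are measured by \(\cN/\cH\), which then behaves like \(e^{(\mu-1/2)s}\).
This is the only place where the threshold enters the stability proof.

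\section{Linearization}\label{ode section}

We turn to the means.
Let
\[
v:=\av\psi',\qquad \kappa^{ij}:=\av{g^{ij}}',\qquad
\zeta:=(\bar X^0,v,\bar X^i,\kappa^{ij}),\qquad \omega:=(\cN/\cH)^2 .
\]
We linearize in \(\zeta\) rather than in \(\bar U\), because every constant \(U\) with \(X(U)=0\) is a solution.

\begin{prop}\label{ode prop}
Under \eqref{standing}, we have \(|\bar U'|\lesssim|\zeta|+\omega\) and
\[
\zeta'=\mathsf M\zeta+O(\delta|\zeta|+\omega),
\]
where \(\mathsf M\) is a constant matrix whose eigenvalues are real and at most \(-(1-\mu)\).
\end{prop}

\begin{proof}
If \(G\) is smooth, then
\begin{equation}\label{taylor}
\av{G(U,\partial U)}=G(\bar U,\av{\partial U})+O(\cN^2).
\end{equation}
Indeed, the linear term of the Taylor expansion has mean zero, and the remainder is bounded by \eqref{basic}.
Note that \(\av{DU}=0\).
Since derivatives of the form \(D\partial U\) have mean zero, we also have \(\av{2\mathsf b^iU_{it}+\mathsf a^{ij}U_{ij}}=O(\cN^2)\).

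Write \(\doteq\) for equality up to \(O(\delta|\bar X|+\delta|\bar U'|+\omega)\).
Take the mean of \eqref{system}, divide by \(\cH^2\), and use \(\partial_t^2+\cH\partial_t=\cH^2(\partial_s^2+(1-\mu)\partial_s)\).
The result is \(\bar U''+(1-\mu)\bar U'\doteq\mu B(\bar U)\).
By \eqref{B},
\begin{equation}\label{ode1}
v'\doteq-(1-\mu)v-\mu\bar X^0,\qquad (\kappa^{ij})'\doteq-(1-\mu)\kappa^{ij}.
\end{equation}
Next take the mean of \eqref{gauge2}, apply \eqref{taylor}, and divide by \(\cH\).
With \(\tr\kappa:=\delta_{ij}\kappa^{ij}\), we get
\begin{equation}\label{ode2}
\av{g^{0i}}'\doteq-\bar X^i,\qquad
\tfrac12\av{g^{00}}'\doteq v-\tfrac12\tr\kappa-\bar X^0 .
\end{equation}
Hence \(|\bar U'|\lesssim|\zeta|+\delta|\bar U'|+\omega\).
For small \(\delta\) this gives the first claim, and it shows that all the errors are \(O(\delta|\zeta|+\omega)\).

Finally, \(\bar X^i=\av{g^{0i}}\) and \((\bar X^0)'\doteq\av{g^{00}}'-2\mu v\).
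So \((\bar X^i)'\doteq-\bar X^i\), and
\[
\begin{pmatrix}\bar X^0\\ v\end{pmatrix}'\doteq
\begin{pmatrix}-2&2(1-\mu)\\-\mu&-(1-\mu)\end{pmatrix}
\begin{pmatrix}\bar X^0\\ v\end{pmatrix}-\begin{pmatrix}\tr\kappa\\0\end{pmatrix}.
\]
The full system is block triangular.
Its eigenvalues are \(-(1+\mu)\) and \(-2(1-\mu)\) from this block, together with \(-1\) and \(-(1-\mu)\).
\end{proof}

\section{The Bootstrap}

Assume now that \(\mu<1/2\), and put \(\nu:=\gamma-\mu\).
Both for \(\mu>0\) and for \(\mu=0\), we have
\begin{equation}\label{nu}
0<2\nu<1-\mu .
\end{equation}

\begin{lem}\label{boot}
There is an \(\epsilon_0>0\) with the following property.
Consider smooth initial values for \eqref{system} which satisfy \eqref{gauge2}, the constraints, and
\[
\|U(0)\|_{H^{r+1}}+\|U_t(0)\|_{H^r}\le\epsilon\le\epsilon_0 .
\]
Then the solution exists for all \(t\ge0\), and
\begin{equation}\label{improved}
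\cN\lesssim\epsilon e^{-\gamma s},\qquad
|\bar X|+|\bar U'|\lesssim\epsilon e^{-2\nu s},\qquad |\bar U|\lesssim\epsilon .
\end{equation}
\end{lem}

\begin{proof}
Suppose that on an interval \([0,t_1)\) the solution exists and satisfies
\begin{equation}\label{assume}
|\bar U|\le\delta,\qquad\Theta\le\delta e^{-\nu s}.
\end{equation}
This holds for some \(t_1>0\) if \(\epsilon\) is much smaller than \(\delta\).
The gauge condition holds by Lemma \ref{reduction}.
We prove \eqref{improved} on \([0,t_1)\), with constants independent of \(t_1\).

\begin{description}
\item[Bound on the energy]
We have \(\int\Theta\,ds\le\delta/\nu\) and \(\int\mu\cH\,ds\le1\).
Proposition \ref{energy prop} and Gr\"onwall's inequality give \(\cE\lesssim\epsilon^2e^{-2\gamma s}\).
Hence \(\cN\lesssim\epsilon e^{-\gamma s}\) and \(\omega\lesssim\epsilon^2e^{-2\nu s}\).

\item[Bound on the means]
By \eqref{nu} we can choose \(\nu_1\) and \(\nu_2\) with \(2\nu<\nu_1<\nu_2<1-\mu\).
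By Proposition \ref{ode prop} there is an inner product for which \((\mathsf M\zeta,\zeta)_*\le-\nu_2|\zeta|_*^2\).
If \(\delta\) is small, then
\[
|\zeta|_*'\le-\nu_1|\zeta|_*+C\epsilon^2e^{-2\nu s}
\]
wherever \(\zeta\neq0\).
So \(|\zeta|\lesssim\epsilon e^{-2\nu s}\).
The same bound holds for \(\bar U'\) by Proposition \ref{ode prop}, and integrating it gives \(|\bar U|\lesssim\epsilon\).

\item[Closing the argument]
We have shown that \(|\bar U|\le C\epsilon\) and \(\Theta\le C\epsilon e^{-\nu s}\).
With \(\delta\) fixed, these improve \eqref{assume} by a factor \(2\) once \(\epsilon_0\) is small.
They also keep \((U,U_t)\) small in \(H^{r+1}\times H^r\).
Since \(r>n/2+1\), the continuation criterion for quasilinear wave equations extends the smooth solution beyond any finite \(t_1\), and \eqref{assume} persists.
Thus we may take \(t_1=\infty\).\qedhere
\end{description}
\end{proof}

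\section{Asymptotic Behavior}

We can now state the first main result.

\begin{thm}\label{stable thm}
Let \(n\ge2\), \(2/(n+1)<p\le1\) and \(r>n/2+1\).
There is an \(\epsilon_0>0\) such that the following holds.
Take smooth data for \eqref{einstein} on \(\T^n\), satisfying the constraints, within distance \(\epsilon\le\epsilon_0\) of the data of \eqref{flrw}.
The distance is measured in \(H^{r+1}\) for the metric and \(\phi\), and in \(H^r\) for the second fundamental form and the normal derivative of \(\phi\).

Then the maximal globally hyperbolic development is future causally geodesically complete.
The future of the initial hypersurface is \([0,\infty)\times\T^n\) in the gauge \eqref{gauge}.
There is a constant \(U_\infty=O(\epsilon)\) with \(X(U_\infty)=0\) such that
\begin{align}
\|U-\bar U\|_{H^{r+1}}+\|\partial_t(U-\bar U)\|_{H^r}&\lesssim\epsilon e^{-\gamma s},\label{rate1}\\
|\bar U-U_\infty|+|\bar U'|&\lesssim\epsilon e^{-2\nu s}.\label{rate2}
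\end{align}
For \(p<1\), the two rates are \(T^{-(n-1)p/2}\) and \(T^{2-(n+1)p}\), where \(T\) is related to \(t\) as in \eqref{flrw}.
In particular, \eqref{flrw} is future stable.
\end{thm}

The limit \(U_\infty\) is itself an FLRW solution.
It has \(g_{0i}=0\), \(g_{00}=-e^{2\mu\psi_\infty}\) and constant \(g_{ij}\), and an affine change of \(t\) turns it into \eqref{flrw} on a nearby flat torus.

\begin{proof}
The initial values chosen before Lemma \ref{reduction} are \(O(\epsilon)\) in \(H^{r+1}\times H^r\).
By Lemmas \ref{reduction} and \ref{boot}, we obtain a solution of \eqref{einstein} on \([0,\infty)\times\T^n\).
Estimate \eqref{rate1} follows from \eqref{basic} and \eqref{improved}.
Integrating the bound on \(\bar U'\) gives \eqref{rate2}, and \(\bar X\to0\) gives \(X(U_\infty)=0\).
For the rates in \(T\), use \(e^s=(T/T_0)^{(n-1)p}\) and \((n-1)p(1-2\mu)=(n+1)p-2\).

Consider a future inextendible causal geodesic of \(\bar g\), normalized by \(\bar g(\dot x,\dot x)\in\{0,-1\}\).
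Since \(g\) is close to \(\eta\), we have \(t\to\infty\) along it.
Let \(\xi_\alpha=\bar g_{\alpha\beta}\dot x^\beta\) and \(\vec\xi=(\xi_1,\dots,\xi_n)\), and use Euclidean norms.
The conformal factor \(e^{f/(n-1)}\) is comparable to \(a\).
So \(\dot t\) is comparable to \(a^{-2}|\xi|\), and the normalization gives \(|\xi|\lesssim|\vec\xi|+a\).
The geodesic equation \(\dot\xi_i=-\frac12\partial_i\bar g^{\alpha\beta}\xi_\alpha\xi_\beta\) involves only spatial derivatives, and these are \(O(a^{-2}\cN)\).
Therefore
\[
|d\vec\xi/dt|\lesssim\cN\,(|\vec\xi|+a).
\]
Now \(\int\cN\,dt=\int\cN\cH^{-1}ds<\infty\), and \(a\) is increasing.
By Gr\"onwall's inequality, \(|\xi|/a\) is bounded along the geodesic.
Then \(\dot t\) is bounded, so the affine parameter is unbounded.

Our solution is thus a future complete globally hyperbolic development.
It must then be the entire future of the initial hypersurface in the maximal development.
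\end{proof}

\begin{rem}
For \(p<1\), the bound \eqref{rate1} on \(\partial DU\) is \(e^{-s/2}\), whereas the curvature scale of \eqref{flrw} in these coordinates is \(\cH^2=e^{-2\mu s}\).
The former is larger when \(\mu>1/4\), which for \(n=3\) means \(p<2/3\).
In that range our proof neither needs nor shows that the curvature of the perturbation is small relative to that of the background.
\end{rem}

\section{Instability}

In this section \(1/2\le\mu<1\).
Choose Euclidean coordinates \((\theta,y,z)\), \(z\in\mathbb R^{n-2}\), with the \(\theta\)-axis along a primitive vector of the dual lattice.
Then \(\theta\) descends to a map \(\T^n\to\mathbb R/L\mathbb Z\) for some \(L>0\).
Let \(\sigma:=(2+2\mu)^{-1/2}\).
Given functions \(V,\rho,l\) of \((\tau,\theta)\), put
\begin{equation}\label{ansatz}
\begin{gathered}
g=-N^2d\tau^2+M^2d\theta^2+e^{2\sigma V}dy^2+|dz|^2,\qquad f=\tau-\sigma V,\\
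N^2:=\frac{e^{l+2\mu f}}{1-\mu},\qquad M:=Ne^{\rho-\tau}.
\end{gathered}
\end{equation}
With \(c:=N/M=e^{\tau-\rho}\) and \(J:=\frac12(V_\tau^2+c^2V_\theta^2)\), consider the system
\begin{align}
(e^\rho V_\tau)_\tau&=(e^{2\tau-\rho}V_\theta)_\theta,\label{V eq}\\
\rho_\tau&=e^l,\label{rho eq}\\
l_\tau+\rho_\tau&=1-\mu+J,\label{l eq}\\
l_\theta&=V_\tau V_\theta .\label{mom}
\end{align}
For \(\mu=3\), these would be the polarised vacuum equations of \cite{BIL}.
Fix a smooth nonconstant function \(V_0(\theta)\), and take
\begin{equation}\label{data}
V=\epsilon V_0,\qquad V_\tau=0,\qquad\rho=0,\qquad e^l=1-\mu\qquad\text{at }\tau=0 .
\end{equation}
For \(\epsilon=0\), the solution is \(V=0\), \(\rho=(1-\mu)\tau\), \(e^l=1-\mu\).
This is \eqref{flrw}, with \(\tau=s\).

\begin{lem}\label{plane}
The problem \eqref{V eq}--\eqref{data} has a smooth solution for all \(\tau\ge0\), and \eqref{ansatz} then satisfies \(S=Z=0\).
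\end{lem}

\begin{proof}
We use the light cone argument of \cite{BCIM}.
With \(V_\pm:=V_\tau\pm cV_\theta\), equation \eqref{V eq} becomes
\begin{equation}\label{char}
(\partial_\tau\mp c\,\partial_\theta)V_\pm=-e^lV_\pm+\tfrac12(V_\pm-V_\mp).
\end{equation}
Together with \eqref{rho eq} and \eqref{l eq}, this is a diagonal hyperbolic system for \((V_\pm,\rho,l)\).
It implies that \((\partial_\tau+e^l)(l_\theta-V_\tau V_\theta)=0\), so \eqref{mom} propagates.
As \(e^l>0\), equation \eqref{char} shows that \(\sup|V_\pm|\) grows at most like \(e^\tau\).
On a bounded time interval, \eqref{l eq} then bounds \(l\), first from above and then from below, and \eqref{rho eq} bounds \(\rho\).
Next, \eqref{mom} bounds \(l_\theta\), and hence \(\rho_\theta\).
The derivatives \(\partial_\theta V_\pm\) now solve linear transport equations with bounded coefficients and sources.
So the \(C^1\) norm stays finite, and the solution is global.

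For functions of \((\tau,\theta)\) we have
\[
\Box_fu=N^{-2}e^{-\rho}\left[-(e^\rho u_\tau)_\tau+(e^{2\tau-\rho}u_\theta)_\theta\right].
\]
Therefore \(S_{yy}=-\sigma e^{2\sigma V}\Box_fV=0\) and \(Z=N^{-2}(e^l-\rho_\tau)-\sigma\Box_fV=0\).
All other components of \(S\) with an index \(y\) or \(z\) vanish identically.
Let \(\tilde g=-N^2d\tau^2+M^2d\theta^2\), and let \(K\) be its curvature.
The remaining components are
\[
S_{ab}=K\tilde g_{ab}-\nabla_a\nabla_b\tau-\sigma^2V_aV_b-\mu f_af_b,\qquad a,b\in\{\tau,\theta\}.
\]
Using \(\sigma^2(1+\mu)=1/2\), we find
\begin{align*}
S_{\tau\tau}+c^2S_{\theta\theta}&=\partial_\tau\log(NM)-J-\mu+2\mu\sigma V_\tau=l_\tau+\rho_\tau-(1-\mu)-J=0,\\
S_{\tau\theta}&=\partial_\theta\log N-\tfrac12V_\tau V_\theta+\mu\sigma V_\theta=\tfrac12(l_\theta-V_\tau V_\theta)=0 .
\end{align*}
Hence \(S=\chi\tilde g\) for some function \(\chi\), and \(\dv S=d\chi+\chi\sigma\,dV\).
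Now \eqref{bianchi} reads \(\chi\,d\tau=0\), so \(\chi=0\).
\end{proof}

From here on \(\epsilon\ne0\), and a prime denotes \(d/d\tau\).
Define
\[
\Pi:=\int_0^Le^\rho d\theta,\qquad\av u_\rho:=\Pi^{-1}\int_0^Lu\,e^\rho d\theta,\qquad
\varkappa:=\Pi e^{-\tau},\qquad Y:=\av{e^l}_\rho,\qquad j:=\av J_\rho .
\]
Then \(\Pi'=Y\Pi\) and \(\varkappa'=(Y-1)\varkappa\).
We have \(j>0\) at all times, because \eqref{char} is linear in \(V_\pm\) and \(V_0\) is not constant.
The quantity \(\int e^\rho V_\tau\,d\theta\) is conserved, so \(\av{V_\tau}_\rho=0\) by \eqref{data}.
The correction and the corrected energy are
\[
\Lambda_\rho:=\tfrac12\av{V_\tau(V-\av V_\rho)}_\rho=\tfrac12\av{VV_\tau}_\rho,\qquad h:=j+\Lambda_\rho .
\]

\begin{lem}\label{plane ode}
We have
\begin{equation}\label{osc}
\osc l\le\varkappa j,\qquad\osc V\le\varkappa\sqrt{2j},\qquad|\Lambda_\rho|\le\tfrac12\varkappa j .
\end{equation}
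As long as \(\varkappa\le1\) and \(Y,h\le K_0\), we have \(h>0\) and
\begin{equation}\label{LV}
(\log Y)'=1-\mu-Y+h+O(\varkappa),\qquad(\log h)'=1-2Y+O(\varkappa),
\end{equation}
with constants depending only on \(K_0\).
\end{lem}

\begin{proof}
By \eqref{mom}, \(|l_\theta|\le J/c\), and \(\int J/c\,d\theta=\varkappa j\).
Similarly, \(\osc V\le\int|V_\theta|\,d\theta=\varkappa\av{c|V_\theta|}_\rho\).
The Cauchy--Schwarz inequality now gives the rest of \eqref{osc}.

The evolution equations imply that
\[
(e^{\rho+l})_\tau=e^{\rho+l}(1-\mu+J),\qquad
(e^\rho J)_\tau=e^\rho(c^2V_\theta^2-e^lJ)+(e^\tau cV_\tau V_\theta)_\theta .
\]
Integrating these, and integrating \eqref{V eq} against \(V\), we obtain
\begin{align*}
Y'&=(1-\mu-Y)Y+\av{e^lJ}_\rho,\\
j'&=-Yj-\av{e^lJ}_\rho+\av{c^2V_\theta^2}_\rho,\\
\Lambda_\rho'&=-Y\Lambda_\rho+\tfrac12\av{V_\tau^2-c^2V_\theta^2}_\rho .
\end{align*}
So \(h'=j-Yh-\av{e^lJ}_\rho\).
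If \(\varkappa\le1\), then \(0<j\le2h\).
By \eqref{osc}, \(j=h(1+O(\varkappa))\) and \(e^l=Y(1+O(\varkappa))\), and \eqref{LV} follows.
\end{proof}

Without its error terms, \eqref{LV} is a predator--prey system in which the waves feed on the potential energy.
The FLRW solution is the fixed point \((Y,h)=(1-\mu,0)\).
Let \(j_*:=\mu-1/2\).
If \(j_*>0\), this point is a saddle, and there is a sink at \((1/2,j_*)\).
We use the classical Lyapunov function
\[
\cF:=2Y-\log Y+h-j_*\log h .
\]
Where \eqref{LV} holds, it gives
\begin{equation}\label{lyap}
\cF'=-\tfrac12(2Y-1)^2+O(\varkappa),\qquad
\big(\log(\varkappa^2h)\big)'=-1+O(\varkappa).
\end{equation}

\begin{prop}\label{attractor}
Let \(\epsilon\ne0\) be sufficiently small.
As \(\tau\to\infty\), we have \(Y\to1/2\) and \(h\to j_*\).
Uniformly in \(\theta\), the function \(V\) converges to a constant, \(Ne^{-\mu\tau}\) converges to a constant \(N_\infty>0\), and
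\[
Me^{-(\mu-1/2)\tau}\to M_\infty(\theta)\quad\text{if }\mu>\tfrac12,\qquad
M\tau^{-1/2}\to M_\infty(\theta)\quad\text{if }\mu=\tfrac12 .
\]
Here \(M_\infty\) is continuous and positive.
\end{prop}

\begin{proof}
Let \(\delta>0\) be small, depending only on \(\mu\).
For \(\epsilon=0\) we have \(\varkappa=Le^{-\mu\tau}\).
By continuous dependence on the data, there is a \(\tau_0\) such that for all small \(\epsilon\neq0\)
\[
\varkappa<\delta,\qquad|Y-(1-\mu)|<\delta,\qquad0<h<\delta\qquad\text{at }\tau=\tau_0 .
\]

\begin{description}
\item[Trapping when \(j_*=0\)]
The function \(2Y-\log Y\) has its minimum \(\cF_0\) at \(Y=1/2\).
Choose \(\delta_1>0\) so that \(\cF\le\cF_0+\delta_1\) and \(h>0\) force \(1/4\le Y\le3/4\) and \(h\le1\).
As long as \(\cF\le\cF_0+\delta_1\), we have \(\varkappa\le\delta e^{-(\tau-\tau_0)/4}\).
Then \eqref{lyap} gives \(\cF\le\cF_0+C\delta\).
If \(C\delta<\delta_1\), these bounds hold for all \(\tau\ge\tau_0\).

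\item[Trapping when \(j_*>0\)]
At time \(\tau_0\) the solution lies in the rectangle
\[
\tfrac12(1-\mu)\le Y\le\tfrac12(1-j_*),\qquad0<h\le\tfrac14j_* .
\]
While it remains there, \(\varkappa\) decreases and \((\log h)'\ge j_*-C\delta\ge j_*/2\).
On the left edge \((\log Y)'\ge\frac12(1-\mu)-C\delta>0\), and on the right edge \((\log Y)'\le-\frac14j_*+C\delta<0\).
So the solution reaches the top edge \(\mathcal K_0\) at a finite time \(\tau_1\), with \(\varkappa(\tau_1)<\delta\).

The set \(\mathcal K:=\{\cF\le\max_{\mathcal K_0}\cF+1\}\) is a compact subset of \((0,\infty)^2\), and it does not depend on \(\delta\).
Suppose that \((Y,h)\in\mathcal K\) and \(\varkappa\le\sqrt\delta\) on an interval starting at \(\tau_1\).
There the second equation of \eqref{lyap} gives \(\varkappa\le C\delta e^{-(\tau-\tau_1)/4}\), and the first then gives \(\cF\le\max_{\mathcal K_0}\cF+C\delta\).
For small \(\delta\) both assumptions are improved, so they hold for all \(\tau\ge\tau_1\).

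\item[Convergence of the means]
In both cases \(\varkappa\) is integrable, \(\cF\) is bounded below, and \(Y,h,Y',h'\) are bounded.
By \eqref{lyap}, \(2Y-1\) is square integrable, so \(Y\to1/2\).
The first equation of \eqref{LV} then gives \(\int_\tau^{\tau+b}(h-j_*)\to0\) for every \(b>0\).
Since \(h\) is Lipschitz, \(h\to j_*\).
By \eqref{lyap} again,
\begin{equation}\label{kappa limit}
e^\tau\varkappa^2h\quad\text{converges to a positive limit.}
\end{equation}
If \(j_*=0\), we also need the rate at which \(h\) decays.
By \eqref{LV}, the function \(u:=Y^2/h\) satisfies \(u'=2Y^2+\varphi u\), where \(\varphi=O(\varkappa)\) is integrable.
So the derivative of \(u\exp\int_\tau^\infty\varphi\) tends to \(1/2\).
Hence \(u/\tau\to1/2\), and \(\tau h\to1/2\).

\item[Convergence of the metric]
By \eqref{osc}, \(e^l-Y=O(\varkappa)\).
Thus \(e^l\to1/2\).
Moreover \(\partial_\tau(\rho-\log\Pi)=e^l-Y\) is integrable, so \(e^\rho/\Pi\) converges uniformly to a positive function.
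Next,
\[
\av V_\rho'=\av{(e^l-Y)(V-\av V_\rho)}_\rho=O(\varkappa^2),\qquad\osc V=O(\varkappa),
\]
so \(V\) converges to a constant.
The claim about \(N\) follows from \eqref{ansatz}.
The claim about \(M=N\varkappa\,e^\rho/\Pi\) then follows from \eqref{kappa limit} and the behavior of \(h\).\qedhere
\end{description}
\end{proof}

So the waves stretch the rescaled torus without bound in the direction in which they travel.
It remains to show that no change of coordinates can hide this.

\begin{thm}\label{unstable thm}
Let \(n\ge2\) and \(1/n<p\le2/(n+1)\).
There is a \(\delta_0>0\), and a set \(\mathcal O\) of data for \eqref{einstein} on \(\T^n\), with the following properties.
\begin{enumerate}
\item \(\mathcal O\) is \(C^\infty\) open among all solutions of the constraints, with no symmetry imposed.
\item \(\mathcal O\) contains the data \eqref{data} for all small \(\epsilon\neq0\), so it accumulates at the data of \eqref{flrw}.
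\item No development of data in \(\mathcal O\) is \(\delta_0\)-close to \eqref{flrw}.
\end{enumerate}
In particular, \eqref{flrw} is not future stable.
\end{thm}

\begin{proof}
The metric \(g\) is determined by \(\bar g\) and \(\phi\) without reference to coordinates.
Let \(\Sigma\) be the initial hypersurface, and let \(d\) be the diameter of the flat torus.
We show that \(\delta_0\)-closeness implies an invariant property:
\begin{quote}
(\(*\)) If \(q_1,q_2\in J^+(\Sigma)\) are joined by a future directed timelike curve of \(g\)-length greater than \(8d\), then \(J^+(\Sigma)\subset J^+(q_1)\cup J^-(q_2)\).
\end{quote}
In the coordinates of Definition \ref{def stable}, \(g-\eta=O(\delta_0)\).
For small \(\delta_0\), curves with \(|dx/dt|\le1/2\) are timelike, and the \(g\)-length of a timelike curve is at most twice the increase in \(t\).
So \(t(q_2)-t(q_1)>4d\).
Any point \(q\) then satisfies \(t(q)-t(q_1)>2d\) or \(t(q_2)-t(q)>2d\).
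In the first case \(q\in J^+(q_1)\), and in the second \(q\in J^-(q_2)\).
This proves (\(*\)).

Now take a solution from Proposition \ref{attractor}.
It embeds in the maximal development of its data, and the level sets of \(\tau\) are Cauchy hypersurfaces there.
For large \(\tau_1\), put \(\tau_2:=\tau_1+9d\,e^{-\mu\tau_1}/N_\infty\).
Let \(q_1,q_2\) be the points with \(\theta=y=0\), \(z=0\) at these two times.
The \(g\)-length of the coordinate segment between them tends to \(9d\) as \(\tau_1\to\infty\).
Causal curves satisfy \(|d\theta/d\tau|\le N/M\).
Between \(\tau_1\) and \(\tau_2\), they therefore change \(\theta\) by at most
\[
\frac{9d+o(1)}{\inf_{\tau\ge\tau_1,\theta}M},
\]
which tends to \(0\).
So for large \(\tau_1\), a point with \(\theta=L/2\) and \(\tau_1<\tau<\tau_2\) lies in neither \(J^+(q_1)\) nor \(J^-(q_2)\).
Thus (\(*\)) fails.

This failure rests on strict inequalities in the compact slab \(0\le\tau\le\tau_2\), so it survives any small \(C^0\) perturbation of \(g\) on that slab.
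By Cauchy stability \cite[Chapter 15]{Rbook}, the development of any sufficiently nearby data contains a copy of the slab, foliated by Cauchy hypersurfaces, on which the solution is as \(C^0\) close as we please to the given one.
Hence (\(*\)) fails for all data in a neighborhood.
Let \(\mathcal O\) be the union of these neighborhoods over all small \(\epsilon\neq0\).
\end{proof}

\appendix
\section{Concordance of Notations with \cite{BIL}}

Set \(Q=0\) and \(A=0\) in \cite{BIL}.
Its equations for \(V,\rho,l\) then agree with \eqref{V eq}--\eqref{mom} for \(\mu=3\) and \(L=1\), and the quantities correspond as follows.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|ccccccc}
\cite{BIL} & \(\Pi\) & \(Y\) & \(E\) & \(\Lambda\) & \(H\) & \(c+2/\sqrt{10}\) & \(d+1/\sqrt{10}\)\\\hline
Section 8 & \(\Pi\) & \(e^{2\tau}\Pi Y\) & \(e^{-2\tau}\Pi j\) & \(e^{-2\tau}\Pi\Lambda_\rho\) & \(\varkappa^2h\) & \(h^{-1/2}\) & \(Yh^{-1/2}\)
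\end{tabular}
\end{center}
The fixed point \(c=d=0\) of \cite{BIL} is our sink \((Y,h)=(1/2,j_*)\) with \(j_*=5/2\).
The convergence of \(e^\tau H\) proved there corresponds to \eqref{kappa limit}.

\begin{thebibliography}{99}

\bibitem{BCIM} B.~K. Berger, P.~T. Chru\'sciel, J. Isenberg and V. Moncrief.
Global foliations of vacuum spacetimes with \(T^2\) isometry.
\emph{Ann. Physics} 260 (1997), 117--148.

\bibitem{BIL} B.~K. Berger, J. Isenberg and A. Layne.
Stability within \(T^2\)-symmetric expanding spacetimes.
arXiv:1812.07766.

\bibitem{Be} L. Bernhardt.
Future stability of solutions of the Einstein-nonlinear scalar field system with decelerated expansion.
arXiv:2508.15303.

\bibitem{BFW} L. Bernhardt, D. Fajman and Z. Wyatt.
Nonlinear stability of Einstein-de Sitter universes.
arXiv:2607.09326.

\bibitem{BO} F. Beyer and T.~A. Oliynyk.
Localized big bang stability for the Einstein-scalar field equations.
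\emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem{CBM} Y. Choquet-Bruhat and V. Moncrief.
Future global in time Einsteinian spacetimes with \(U(1)\) isometry group.
\emph{Ann. Henri Poincar\'e} 2 (2001), 1007--1064.

\bibitem{CLW} E.~J. Copeland, A.~R. Liddle and D. Wands.
Exponential potentials and cosmological scaling solutions.
\emph{Phys. Rev. D} 57 (1998), 4686--4690.

\bibitem{HR} J.~M. Heinzle and A.~D. Rendall.
Power-law inflation in spacetimes without symmetry.
\emph{Comm. Math. Phys.} 269 (2007), 1--15.

\bibitem{Is} R.~A. Isaacson.
Gravitational radiation in the limit of high frequency. II.
\emph{Phys. Rev.} 166 (1968), 1272--1280.

\bibitem{LS} P.~G. LeFloch and J. Smulevici.
Future asymptotics and geodesic completeness of polarized \(T^2\)-symmetric spacetimes.
\emph{Anal. PDE} 9 (2016), 363--395.

\bibitem{Rwave} H. Ringstr\"om.
On a wave map equation arising in general relativity.
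\emph{Comm. Pure Appl. Math.} 57 (2004), 657--703.

\bibitem{Rpower} H. Ringstr\"om.
Power law inflation.
\emph{Comm. Math. Phys.} 290 (2009), 155--218.

\bibitem{Rbook} H. Ringstr\"om.
\emph{The Cauchy Problem in General Relativity}.
European Mathematical Society, Z\"urich, 2009.

\bibitem{Ta} M. Taylor.
Future stability of expanding spatially homogeneous FLRW solutions of the spherically symmetric Einstein--massless Vlasov system with spatial topology \(\mathbb R^3\).
\emph{J. Math. Phys.} 65 (2024).

\end{thebibliography}

\end{document}
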